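\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}

\newcommand\pa{\partial}
\newcommand\bbC{\mathbb C}
\newcommand\bbE{\mathbb E}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\CI{\mathcal C^{\infty}}
\newcommand\tM{\widetilde M}
\newcommand\tX{\widetilde X}
\newcommand\teth{\widetilde{\eth}}
\newcommand\bG{\overline{\Gamma}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\dist{\operatorname{dist}}
\newcommand\rank{\operatorname{rank}}
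\newcommand\sign{\operatorname{sign}}
\newcommand\Pf{\operatorname{Pf}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[Rho invariants and positive scalar curvature]
{Rho invariants of metrics of positive scalar curvature for arbitrary covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed odd dimensional spin manifold of positive scalar curvature and let $\Gamma$ be the group of any Galois cover of $M$. We show that the delocalized eta invariants of the Dirac operator vanish outside finitely many conjugacy classes, all consisting of elements of finite order. In particular, the Atiyah--Patodi--Singer and Cheeger--Gromov rho invariants vanish whenever $\Gamma$ is torsion-free. This was known under the maximal Baum--Connes conjecture, which fails for infinite groups with property~(T). As a consequence, only torsion contributes to the rho term in the index formula for manifolds with foliated boundaries. We also show that normalized eta invariants are eventually constant along residual towers of finite covers.
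\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a compact even dimensional spin manifold with boundary $\pa X=\pa\tX/\Gamma$, where $\pa\tX$ is a Galois cover carrying a $\Gamma$-equivariant fibration $\Phi:\pa\tX\to Y$ over a closed manifold. The fibres descend to the leaves of a foliation $\cF$ of $\pa X$. Give the interior of $X$ a complete metric which near the boundary is
\begin{equation}\label{metric}
 g_{\cF}=\frac{dx^2}{x^4}+\frac{\Phi^*h}{x^2}+\kappa ,
\end{equation}
with $x$ a boundary defining function, $h$ an invariant metric on $Y$ and $\kappa$ an invariant family of metrics on the fibres. If the fibres have positive scalar curvature, the Dirac operator $\eth_X$ is Fredholm. For finite $\Gamma$, Rochon \cite{Rochon}, building on \cite{MM} and \cite{LMP}, proved that
\begin{equation}\label{rochon}
 \Ind(\eth_X^+)=\int_X\widehat A(X,g_{\cF})-\frac1{|\Gamma|}\int_Y\widehat A(Y,h)\,\widehat\eta+\frac{\rho}{2}.
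\end{equation}
Here $\widehat\eta$ is the eta form of Bismut and Cheeger \cite{BC}. The last term, which is absent for fibrations, compares the eta invariants of $\pa\tX$ and $\pa X$. Non-compact leaves require $\Gamma$ to be infinite, and understanding this term then becomes a case of a well-known general problem.

Let $M$ be a closed odd dimensional spin manifold of positive scalar curvature with Dirac operator $\eth$, and let $\tM\to M$ be a Galois cover with group $\Gamma$. The rho invariants of Atiyah, Patodi and Singer \cite{APS} and of Cheeger and Gromov \cite{CG} are
\[
 \rho_\pi=\eta(\eth_\pi)-\dim\pi\cdot\eta(\eth),\qquad \rho_{(2)}=\eta_{(2)}-\eta(\eth).
\]
Here $\eth_\pi$ is $\eth$ twisted by a finite dimensional unitary representation $\pi$ of $\Gamma$, and $\eta_{(2)}$ is the $L^2$-eta invariant of the cover. When $\Gamma$ has torsion, these invariants are a basic tool for distinguishing metrics of positive scalar curvature \cite{BG,PS2}. When $\Gamma$ is torsion-free, they are expected to vanish. This is the counterpart for scalar curvature of the conjectures of Weinberger \cite{Weinberger} and Mathai \cite{Mathai} on the signature operator.

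The expected vanishing is known when the Baum--Connes assembly map for the \emph{maximal} $C^*$-algebra of $\Gamma$ is an isomorphism; see Keswani \cite{Keswani}, Piazza and Schick \cite{PS1}, Higson and Roe \cite{HR}, and Benameur and Roy \cite{BR}. That hypothesis excludes every infinite group with property~(T). Lott \cite{Lott} introduced finer invariants $\eta_{[\gamma]}$, one for each conjugacy class of $\Gamma$. For $\gamma$ of infinite order, they are known to vanish if the class has polynomial growth and $\Gamma$ satisfies a form of the Baum--Connes conjecture \cite{PS1,XY}. Their convergence and their approximation by finite covers are studied in \cite{CWXY,WXY}, under hypotheses such as a large spectral gap or the rational maximal Baum--Connes conjecture.

In this paper, we remove all hypotheses on the group. We prove that \emph{$\eta_{[\gamma]}=0$ for every $\gamma$ of infinite order, and for all but finitely many classes of finite order} (see Theorem~\ref{main}). Hence there are elements $\gamma_1,\ldots,\gamma_k$ of finite order such that
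\[
 \eta(\eth_\pi)=\dim\pi\cdot\eta_{(2)}+\sum_{i=1}^k\tr\pi(\gamma_i)\,\eta_{[\gamma_i]}
\]
for all $\pi$. In particular, \emph{$\rho_\pi=\rho_{(2)}=0$ for every torsion-free group} (see Corollary~\ref{rho}). We deduce a version of \eqref{rochon} for infinite $\Gamma$ in which the rho term is a finite sum over torsion classes (see Theorem~\ref{index}). The proof uses the pointwise positivity in the Lichnerowicz formula, and not just a spectral gap. It therefore says nothing about the signature operator.

The argument uses no $K$-theory. Kato's inequality shows that the positive spectral projection $P$ on $\tM$ decays exponentially in an $\ell^1$ sense. Since $P=P^n$, the number $\eta_{[\gamma]}$ is a sum over $\gamma$-periodic paths in $\Gamma$ with $n$ steps per period, of total mass at most $B^n$. For odd $n$, this sum does not change if each term is multiplied by the average Pfaffian of the curvature of a connection for translation in time. We construct a connection whose Pfaffian is much smaller than $B^{-n}$. A path which moves fast is timed by its distance to nearby points of $\Gamma$, and this gives a curvature of small norm. A path which moves slowly is timed by a few randomly chosen points, and this gives a curvature which is nearly of small rank.

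Several ingredients come from elsewhere. Killing traces at elements of infinite order by powers of an Euler class is the approach of Burghelea \cite{Burghelea} and Eckmann \cite{Eckmann} to the conjecture of Bass \cite{Bass}; for its $\ell^1$ version, see \cite{BCM}. Our reference connection is Kontsevich's \cite{Kontsevich}. The weights of \S~\ref{fast} are a variant of Gromov's smoothing \cite{Gromov}. In \S~\ref{random} we combine Maurey's sampling argument, the random radii of Linial and Saks \cite{LS}, and the algorithm of Moser and Tardos \cite{MT}. Our combinatorial result, Theorem~\ref{vanishing}, also applies to idempotent matrices over $\bbC\Gamma$, for which it gives the conclusion of Bass's conjecture. The author recalls, but has not been able to check, that proofs of that conjecture and of its $\ell^1$ version, also based on cyclic cycles of high degree and Pfaffians, were announced by OpenAI in 2026. No priority is claimed for that case or for that general strategy, and no result of that work is used.

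The first two sections reduce the main theorem to a statement about weights on tuples of group elements. In \S~\ref{connections}, the total weight of a conjugacy class is bounded in terms of an arbitrary connection. The two parts of our connection are built in \S\S~\ref{fast}--\ref{slow} and assembled in \S~\ref{proof}. Foliated boundaries are treated in \S~\ref{foliated}, and further consequences in \S~\ref{applications}.

\section{Delocalized eta invariants}\label{eta}

We will work in the following setting.

\begin{assumption}\label{positive}
The manifold $M$ is closed, connected and odd dimensional, and $\eth$ is the Dirac-type operator of a Hermitian Clifford module with Clifford connection. In the formula $\eth^2=\nabla^*\nabla+\mathcal R$, we have $\mathcal R\ge\kappa_0$ pointwise for a constant $\kappa_0>0$.
\end{assumption}

By the Lichnerowicz formula, the Dirac operator of a spin manifold of positive scalar curvature qualifies. Let $\tM\to M$ be a connected Galois cover whose group $\Gamma$ acts on the left, and let $\teth$ be the lift of $\eth$. The group $\Gamma$ is finitely generated, and we write $|g|$ for a word length on it. Fix a relatively compact Borel fundamental domain $\cD\subset\tM$. If $K_t$ is the Schwartz kernel of $\teth e^{-t\teth^2}$, set
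\begin{equation}\label{etag}
 \eta_g=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\int_{\cD}\tr K_t(x,gx)\,dx\,dt,\qquad g\in\Gamma .
\end{equation}
For $g=e$, the integral converges at $t=0$ by \cite{BF}, and $\eta_e=\eta_{(2)}$.

The translates of $\cD$ identify the $L^2$-sections over $\tM$ with $\ell^2(\Gamma)\otimes\cH$, where $\cH$ is the space of $L^2$-sections over $\cD$. A $\Gamma$-invariant operator $S$ then has matrix entries $S(u,v)=S_{u^{-1}v}$ acting on $\cH$. Denoting the trace norm by $\|\cdot\|_1$, put
\[
 \|S\|_a=\sum_{g}e^{a|g|}\|S_g\|,\qquad \|S\|_{1,a}=\sum_ge^{a|g|}\|S_g\|_1 .
\]

\begin{lemma}\label{heat}
There are $a>0$ and $C$ such that $\|\teth e^{-t\teth^2}\|_{1,a}\le Ce^{-\kappa_0t/2}$ for $t\ge3$.
\end{lemma}
\begin{proof}
Let $H_t$ be the kernel of $e^{-t\teth^2}$ and $p_t$ the scalar heat kernel of $\tM$. By Kato's inequality \cite{HSU}, $|H_t(x,y)|\le e^{-\kappa_0t}p_t(x,y)$. For $1\le t\le2$, the kernels $H_t$, $K_t$ and $p_t$ are $O(e^{-c\dist(x,y)^2})$ by \cite{CGT}. The function
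\[
 m(t)=\sup_x\int p_t(x,y)e^{b\dist(x,y)}\,dy
\]
is submultiplicative and bounded on $[1,2]$, and $m(1)\to1$ as $b\to0$. So we can fix $b>0$ with $m(t)\le Ce^{\kappa_0t/2}$ for $t\ge1$. Fix $x_0\in\cD$ and choose $a>0$ with $a|g|\le b\dist(x_0,gx_0)+C$ for all $g$.

The identity $K_t(x,y)=\iint K_1(x,x')H_{t-2}(x',y')H_1(y',y)\,dx'dy'$ expresses the operator as an integral of operators of bounded rank. Hence
\[
 \|(\teth e^{-t\teth^2})_g\|_1\le Ce^{-\kappa_0t}\iint e^{-c\dist(x_0,x')^2}p_{t-2}(x',y')e^{-c\dist(y',gx_0)^2}dx'dy' .
\]
Multiply by $e^{b\dist(x_0,gx_0)}$, apply the triangle inequality and sum over $g$. Since volumes grow at most exponentially, the result is at most $Ce^{-\kappa_0t}m(t-2)$.
\end{proof}

Together with the Gaussian estimates for $t\le3$, this shows that the integrals \eqref{etag} and their sum over $g\ne e$ converge absolutely.

\begin{definition}
The \textbf{delocalized eta invariant} of the conjugacy class $[\gamma]$ of $\gamma\ne e$ is $\eta_{[\gamma]}=\sum_{g\in[\gamma]}\eta_g$.
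\end{definition}

The kernel of $\eth_\pi e^{-t\eth_\pi^2}$ is $\sum_gK_t(x,gy)\otimes\pi(g)$. Therefore
\begin{equation}\label{sum}
 \eta(\eth_\pi)=\dim\pi\cdot\eta_{(2)}+\sum_{[\gamma]\ne[e]}\tr\pi(\gamma)\,\eta_{[\gamma]}.
\end{equation}
We can now state the main result.

\begin{theorem}\label{main}
Under Assumption~\ref{positive}, $\eta_{[\gamma]}=0$ for every $\gamma\in\Gamma$ of infinite order. Moreover, $\eta_{[\gamma]}\neq0$ for only finitely many conjugacy classes.
\end{theorem}

\begin{corollary}\label{rho}
The number $\eta(\eth_\pi)$ depends only on the values of the character of $\pi$ at elements of finite order. If $\Gamma$ is torsion-free, then $\rho_{(2)}=0$, and $\rho_\pi=0$ for every finite dimensional unitary representation $\pi$ of $\Gamma$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{main} in \eqref{sum}, for $\pi$ and for the trivial representation.
\end{proof}

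The rest of the analysis is contained in the next lemma. Since $\teth^2\ge\kappa_0$, the operator $P=\frac12(1+\sign\teth)$ is a projection.

\begin{lemma}\label{split}
For $0<\epsilon\le1$, there is a decomposition $P=P^\epsilon+Q^\epsilon$ into invariant operators, where $P^\epsilon$ has propagation at most $\epsilon$ and $Q^\epsilon$ has a smooth kernel. With $C$ independent of $\epsilon$,
\[
 \|P\|_a\le C,\qquad\|P^\epsilon\|_a\le C,\qquad\|Q^\epsilon\|_{1,a}\le C\epsilon^{-C}.
\]
\end{lemma}
\begin{proof}
We have $\sign\lambda=f(\lambda)+\pi^{-1/2}\int_3^\infty t^{-1/2}\lambda e^{-t\lambda^2}dt$, where
\[
 f(\lambda)=\frac1\pi\int_{\bbR}\frac{\sin(s\lambda)}{s}\,e^{-s^2/12}\,ds .
\]
Let $\chi\in\CI_c((-1,1))$ be even and equal to $1$ near $0$. Define $f_\epsilon$ by inserting the factor $\chi(s/\epsilon)$ in this integral, and set $P^\epsilon=\frac12(1+f_\epsilon(\teth))$. The function $f_\epsilon$ is the convolution of $f$ with a function whose $L^1$-norm is independent of $\epsilon$, so it is uniformly bounded. By finite propagation speed, $P^\epsilon$ has propagation at most $\epsilon$. Thus $\|P^\epsilon\|_a\le C$.

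The Fourier transform of $f-f_\epsilon$ is smooth, with $k$th derivative $O(\epsilon^{-k-1}e^{-s^2/24})$. By \cite{CGT}, the kernel of $(f-f_\epsilon)(\teth)$ and any fixed number of its derivatives are $O(\epsilon^{-C}e^{-c\dist(x,y)^2})$. With Lemma~\ref{heat}, this gives the bound on $Q^\epsilon$. The bound on $P$ follows by taking $\epsilon=1$.
\end{proof}

\section{Cyclic weights}\label{weights}

We next isolate the properties of $P$ that will be used.

\begin{definition}\label{cyclic}
A \textbf{cyclic weight} on a finitely generated group $\Gamma$ is a complex function $c$ on the set of tuples $(g_1,\ldots,g_n)$ with $n\ge1$ and $g_1\cdots g_n\ne e$, such that
\begin{itemize}
\item[(i)] there are $a,B>0$ with $\sum e^{a(|g_1|+\cdots+|g_n|)}|c(g_1,\ldots,g_n)|\le B^n$ for each $n$;
\item[(ii)] $c(g_2,\ldots,g_n,g_1)=c(g_1,\ldots,g_n)$;
\item[(iii)] $\sum_{gg'=g_1}c(g,g',g_2,\ldots,g_n)=c(g_1,\ldots,g_n)$.
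\end{itemize}
For $\gamma\ne e$, we write $c[\gamma]=\sum_{g\in[\gamma]}c(g)$.
\end{definition}

\begin{proposition}\label{weight}
Under Assumption~\ref{positive}, there is a cyclic weight with $c(g)=\eta_g/2$ for all $g\neq e$.
\end{proposition}
\begin{proof}
Choose $r\in(0,1]$ with $\dist(x,gx)\ge r$ for all $x\in\tM$ and $g\ne e$. Split $\cD$ into finitely many Borel sets $\cD_i$ of diameter less than $r/2$, and let $1_i$ be the corresponding projections of $\cH$. Set
\begin{equation}\label{cdef}
 c(g_1,\ldots,g_n)=\sum_i\Tr(1_iP_{g_1}\cdots P_{g_n}1_i).
\end{equation}
To see that this makes sense, take $\epsilon=r/3n$. The sets $\cD_i$ and $g_1\cdots g_n\cD_i$ are at distance more than $n\epsilon$, so $1_iP^\epsilon_{g_1}\cdots P^\epsilon_{g_n}1_i=0$. Consequently,
\[
 1_iP_{g_1}\cdots P_{g_n}1_i=\sum_{j=1}^n1_iP^\epsilon_{g_1}\cdots P^\epsilon_{g_{j-1}}Q^\epsilon_{g_j}P_{g_{j+1}}\cdots P_{g_n}1_i .
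\]
By Lemma~\ref{split}, these operators are of trace class. The sum of their trace norms, with the weights in (i), is at most $n^CC^n$. This proves (i).

The same argument applies with a projection $1_k$ inserted between two factors. So if $S=1_iP_{g_1}1_k$ and $S'=1_kP_{g_2}\cdots P_{g_n}1_i$, then both $SS'$ and $S'S$ are of trace class. Their traces agree by Lidskii's theorem, and summing over $i$ and $k$ gives (ii). Property (iii) follows from $P^2=P$, since the series involved converges in trace norm.

Finally, $c(g)$ is the integral over $\cD$ of the trace of the kernel of $P$ at $(x,gx)$. Off the diagonal this kernel is $\frac1{2\sqrt\pi}\int_0^\infty t^{-1/2}K_t\,dt$, so $c(g)=\eta_g/2$.
\end{proof}

Theorem~\ref{main} is therefore a consequence of the following result, which is proved in the next five sections.

\begin{theorem}\label{vanishing}
Let $c$ be a cyclic weight on a finitely generated group $\Gamma$. There is a constant $R$ such that $c[\gamma]=0$ unless $\gamma$ has finite order and is conjugate to an element of length at most $R$.
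\end{theorem}

\section{Connections on spaces of paths}\label{connections}

Fix $\gamma\ne e$. We denote by $\langle\gamma\rangle$ the subgroup it generates and by $Z$ its centralizer. A \textbf{word} of period $k$ is a sequence $v=(v_j)_{j\in\bbZ}$ in $\Gamma$ with $v_{j+k}=\gamma v_j$. Let $W_k$ be the set of these words, and put
\[
 g_j=v_{j-1}^{-1}v_j,\qquad c(v)=c(g_1,\ldots,g_k),\qquad \ell(v)=|g_1|+\cdots+|g_k| .
\]
The group $Z$ acts freely on $W_k$ on the left. The quotient is the set of $k$-tuples with product in $[\gamma]$. Definition~\ref{cyclic}(iii) thus gives
\begin{equation}\label{total}
 c[\gamma]=\sum_{v\in Z\backslash W_k}c(v).
\end{equation}

Let $\Sigma_k$ be the space of non-decreasing real sequences $s=(s_j)_{j\in\bbZ}$ with $s_{j+k}=s_j+1$. It is a manifold with corners with coordinates $s_1,\ldots,s_k$. The vector field $\xi=\sum_{j=1}^k\pa/\pa s_j$ generates translation in time. The quotient $\Delta_k=\Sigma_k/\bbR$ is a simplex of dimension $k-1$, with barycentric coordinates $s_{j+1}-s_j$. A pair $(v,s)$ defines a \textbf{path}
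\[
 p:\bbR\to\Gamma,\qquad p(t)=v_j\quad\text{for } s_j\le t<s_{j+1},
\]
which satisfies $p(t+1)=\gamma p(t)$.

From now on, $n=2m+1\ge3$ is odd.

\begin{definition}\label{natural}
A \textbf{natural form} is a family of smooth real one-forms $\alpha_v$ on $\Sigma_k$, for $v\in W_k$ and $k\in\{n-1,n\}$, such that
\begin{itemize}
\item[(i)] each $\alpha_v$ is invariant under translation in time;
\item[(ii)] the family is invariant under the shift $(v_j,s_j)\mapsto(v_{j+1},s_{j+1})$;
\item[(iii)] for $v\in W_n$, the restriction of $\alpha_v$ to the face $s_j=s_{j+1}$ is $\alpha_w$, where $w$ is obtained from $v$ by deleting the letters with index in $j+n\bbZ$.
\end{itemize}
We let the family depend measurably on a point $G$ of a probability space with a measure preserving action of $Z$, and we require that $\alpha^{zG}_{zv}=\alpha^G_v$ for $z\in Z$. A natural form is a \textbf{connection} if $\alpha(\xi)=1$.
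\end{definition}

Conditions (ii) and (iii) are automatic for sums and integrals of forms $f_1\,df_2$ in which $f_1$ and $f_2$ are functions of the path $p$. One also checks directly that
\[
 \alpha^0=\sum_{j=1}^k(s_{j+1}-s_j)\,ds_j
\]
is a connection.

For $v\in W_n$, we give $\Sigma_n$ the metric with orthonormal coframe
\[
 e^j=(1+|g_j|)\,ds_j,\qquad 1\le j\le n .
\]
Components of forms will refer to this coframe. A two-form at a point is then a skew $n\times n$ matrix $\Omega$. Let $\sigma_1(\Omega)\ge\sigma_2(\Omega)\ge\cdots$ be its singular values, and set
\[
 \|\Omega\|_w=\max_l\, l\,\sigma_l(\Omega).
\]
The following standard inequalities hold for all matrices:
\begin{gather*}
 \|\Omega\|_w\le\|\Omega\|_1,\qquad \|\Omega+\Omega'\|_w\le2\|\Omega\|_w+2\|\Omega'\|_w,\\
 \sigma_{r+l}(\Omega+\Omega')\le\sigma_l(\Omega)\quad\text{if }\rank\Omega'\le r .
\end{gather*}
Notice also that $\|d\alpha^0\|\le2$.

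\begin{proposition}\label{pfaffian}
Let $\alpha$ be a connection such that, for $v\in W_n$, the forms $\alpha_v$ and $d\alpha_v$ are bounded by a polynomial in $\ell(v)$, uniformly in $s$ and $G$. Then
\[
 |c[\gamma]|\le\sum_{v\in Z\backslash W_n}|c(v)|\,\prod_{j=1}^n(1+|g_j|)\;\sup_{s,G}\prod_{l=1}^{n-1}\sigma_l(d\alpha_v)^{1/2}.
\]
\end{proposition}
\begin{proof}
The forms $d\alpha$, $d\alpha^0$ and $\alpha-\alpha^0$ descend to the simplices $\Delta_k$. There,
\[
 (d\alpha)^m-(d\alpha^0)^m=d\Theta,\qquad \Theta=(\alpha-\alpha^0)\wedge\sum_{i=0}^{m-1}(d\alpha)^i\wedge(d\alpha^0)^{m-1-i}.
\]
For $w\in W_{n-1}$, set $\Psi(w)=\bbE\int_{\Delta_{n-1}}\Theta_w$, where $\bbE$ is the expectation in $G$. This function is $Z$-invariant. It is polynomially bounded in $\ell(w)$, since $w$ is a face of the word obtained by repeating one of its letters. All the sums below therefore converge absolutely.

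The shift permutes the $2m$ barycentric coordinates of $\Delta_{n-1}$ cyclically, so it reverses the orientation. Hence it changes the sign of $\Psi$. As it preserves $c$,
\[
 \sum_{w\in Z\backslash W_{n-1}}c(w)\Psi(w)=0 .
\]
By Stokes' theorem, $\bbE\int_{\Delta_n}d\Theta_v=\sum_{j=0}^{n-1}(-1)^j\Psi(\pa_jv)$, where $\pa_jv$ is the word of the $j$th face. By Definition~\ref{cyclic}(ii) and (iii), the sum of $c(v)$ over the $v$ with $\pa_jv=w$ is $c(w)$. So each $j$ contributes zero to $\sum_vc(v)\bbE\int d\Theta_v$, and
\begin{equation}\label{stokes}
 \sum_{v\in Z\backslash W_n}c(v)\,\bbE\int_{\Delta_n}(d\alpha_v)^m=\sum_{v\in Z\backslash W_n}c(v)\int_{\Delta_n}(d\alpha^0)^m .
\end{equation}

Identify $\Delta_n$ with the slice $s_n=0$. It has volume $1/(2m)!$ in the coordinates $s_1,\ldots,s_{2m}$. On it, $d\alpha^0=\sum_{j<2m}ds_{j+1}\wedge ds_j$ has Pfaffian $\pm1$. By \eqref{total}, the right side of \eqref{stokes} is $\pm\frac{m!}{(2m)!}c[\gamma]$. On the left, $(d\alpha_v)^m=m!\Pf(\Omega')\,e^1\wedge\cdots\wedge e^{2m}$, where $\Omega'$ is a principal submatrix of $d\alpha_v$ of size $n-1$. The result follows, since $\Pf(\Omega')^2=\det\Omega'\le\prod_{l<n}\sigma_l(d\alpha_v)$.
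\end{proof}

\section{Fast paths}\label{fast}

We first fix the parameters. Choose $A\ge1$ with
\begin{equation}\label{growth}
 \sum_{g\in\Gamma}e^{-A|g|}\le2 .
\end{equation}
Let $q$ be a large odd integer. How large will depend only on $A$, $a$ and $B$. Let $n$ be an odd multiple of $q^{44}$ such that
\[
 \tau=q^{44}/n\le1/10 .
\]
At the end, $n$ will tend to infinity with $q$ fixed. Constants denoted $C$ depend only on $A$, $a$ and some cut-off functions chosen once and for all. Constants denoted $C_q$ may also depend on $q$ and $\gamma$. Neither depends on $n$, $v$, $s$ or $G$. Our forms are defined for words of any period, and are estimated for $v\in W_n$.

Let $\varphi\in\CI_c((0,1))$ be non-negative with integral $1$. For $t\in\bbR$ and $0<\tau'\le\tau$, a path defines a probability measure $\nu_{t,\tau'}$ on $\Gamma$ by
\[
 \nu_{t,\tau'}(f)=\frac1{\tau'}\int_{\bbR}\varphi\Big(\frac{u-t}{\tau'}\Big)f(p(u))\,du .
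\]
This is a smooth function of $(s,t)$. Its differential in $s$ is
\begin{equation}\label{dnu}
 d\,\nu_{t,\tau'}(f)=\frac1{\tau'}\sum_{j\in\bbZ}\varphi\Big(\frac{s_j-t}{\tau'}\Big)\big(f(v_{j-1})-f(v_j)\big)\,ds_j .
\end{equation}
For $o\in\Gamma$ let $f_o(x)=|o^{-1}x|$. With $\tau_i=2^{-i}\tau$, set
\[
 r_i(o,t)=\nu_{t,\tau_i}(f_o),\qquad E_i=\int_0^1r_i(p(t),t)\,dt .
\]
Thus $E_0$ measures how far the path moves, on average, in time $\tau$.

\begin{proposition}\label{fastform}
There is a natural form $\beta_f$, independent of $G$, such that
\[
 |\beta_f|\le C_qn,\qquad\|d\beta_f\|_1\le C(\log q)^2n,
\]
and such that $\beta_f(\xi)\ge E_0-6$ whenever $\ell(v)\le qn$.
\end{proposition}
\begin{proof}
Let $J=\lceil45\log_2q\rceil$. The function $\varphi_1(x)=\int_0^x(\varphi(y)-2\varphi(2y))\,dy$ has compact support in $(0,1)$. For $0\le i<J$, put
\[
 H_i(o,t)=\int_{\bbR}\varphi_1\Big(\frac{u-t}{\tau_i}\Big)f_o(p(u))\,du,\qquad S_i=r_i-r_{i+1}.
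\]
Translation by $\epsilon$ replaces $p$ by $p(\cdot-\epsilon)$, so $\xi H_i=S_i$. Let $\mu_i(\cdot,t)$ be the probability measure on $\Gamma$ proportional to $e^{F_i(\cdot,t)}$, where
\[
 F_i=A(JS_i-r_{i+1}).
\]
For a given word, $S_i$ is bounded uniformly in $o$. By Jensen's inequality and \eqref{growth}, we have $\sum_oe^{-Ar_{i+1}(o,t)}\le2$. The derivatives of $F_i$ and $H_i$ in $s$ are also bounded uniformly in $o$. So the formula
\[
 \beta_f=\sum_{i=0}^{J-1}\Big(1+\frac1J\Big)^i\int_0^1\sum_{o\in\Gamma}\mu_i(o,t)\,dH_i(o,t)\;dt
\]
defines a smooth form. The sum over $o$ is unchanged when the path is multiplied on the left by an element of $\Gamma$. In particular, it is $1$-periodic in $t$. Since $\mu_i$ and $H_i$ depend only on $o$ and $p(t+\cdot)$, the form $\beta_f$ is natural.

Let $n_i(t)$ be the number of $j\in\bbZ$ with $t<s_j<t+\tau_i$, so that $\int_0^1n_i\,dt=n\tau_i$. We have $|f_o(v_{j-1})-f_o(v_j)|\le|g_j|$. By \eqref{dnu} and its analogue for $H_i$,
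\[
 |dH_i|\le Cn_i^{1/2},\qquad|dF_i|\le CJ\tau_i^{-1}n_i^{1/2}.
\]
The first inequality bounds $\beta_f$. Since $d\mu_i=\mu_i(dF_i-\sum_o\mu_i\,dF_i)$, the two together give
\[
 \Big\|\sum_od\mu_i\wedge dH_i\Big\|_1\le CJn_i/\tau_i .
\]
Integrating in $t$ and summing over $i$, we get $\|d\beta_f\|_1\le CJ^2n$.

For the lower bound, fix $i$ and $t$. The function $\Lambda(x)=\log\sum_oe^{xS_i-Ar_{i+1}}$ is convex, with $\Lambda(0)\le\log2$ and $\Lambda(AJ)\ge F_i(p(t),t)$. Hence
\[
 \sum_o\mu_iS_i=\Lambda'(AJ)\ge\frac{\Lambda(AJ)-\Lambda(0)}{AJ}\ge r_i(p(t),t)-\Big(1+\frac1J\Big)r_{i+1}(p(t),t)-\frac1J .
\]
After integration in $t$, the sum over $i$ telescopes and gives $\beta_f(\xi)\ge E_0-3E_J-3$. Finally, $\int_0^1|p(t)^{-1}p(t+u)|\,dt\le u\,\ell(v)$ for $u\ge0$. So if $\ell(v)\le qn$, then $E_J\le2^{-J}q^{45}\le1$.
\end{proof}

\section{A random choice of centres}\label{random}

To handle slow paths, we need to assign a small set of nearby points to every concentrated probability measure. We will do so by a competition with random handicaps.

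Let $N$ be the number of elements of $\Gamma$ of length at most $4q$. By \eqref{growth}, $N\le e^{q^2}$ for large $q$. Give $\bG=\langle\gamma\rangle\backslash\Gamma$ the quotient of the word metric. Its balls $B(y,4q)$ have at most $N$ elements, and $Z$ acts on it by isometries. For a function $G:\bG\to[0,1/8]$ and a probability measure $\nu$ on $\bG$, define the \textbf{scores}
\begin{equation}\label{score}
 a_y=G_y+\nu(B(y,q)),\qquad a_*=\max\Big\{\frac34,\ \sup_ya_y\Big\}.
\end{equation}

\begin{lemma}\label{centres}
For $q$ large, there is a $Z$-invariant probability measure on $[0,1/8]^{\bG}$ such that almost every $G$ has the following property. For every probability measure $\nu$ on $\bG$, at most $q^{12}$ points $y$ satisfy $a_y\ge a_*-2q^{-3}$.
\end{lemma}
\begin{proof}
Write $k=q^{12}$. We first reduce to a locally finite family of conditions. For $y_0\in\bG$, consider the vectors $x=(\nu'(B(y,q)))_{y\in B(y_0,2q)}$, where $\nu'$ is an average of $q^9$ Dirac masses. Only the masses in $B(y_0,3q)$ matter, so there are at most $(N+1)^{q^9}$ such vectors. Let $\mathcal E(y_0,x)$ be the event that more than $k$ of the numbers $G_y+x_y$, for $y\in B(y_0,2q)$, are within $4q^{-3}$ of their maximum.

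Suppose that the property fails for some $\nu$, and let $y_0$ be one of the points with $a_y\ge a_*-2q^{-3}$. All these points satisfy $\nu(B(y,q))>1/2$, so they lie in $B(y_0,2q)$. Sample $q^9$ independent points from $\nu$. We have $2Ne^{-2q^3}<1$. By Hoeffding's inequality, the empirical measure $\nu'$ therefore has a positive probability of satisfying
\[
 |\nu'(B(y,q))-\nu(B(y,q))|\le q^{-3}\qquad\text{for all }y\in B(y_0,2q).
\]
For the corresponding $x$, the event $\mathcal E(y_0,x)$ occurs. It is thus enough to find an invariant measure for which none of these events occurs.

Let the $G_y$ at first be independent, with density proportional to $e^{-q^3u}$ on $[0,1/8]$. Fix $y_0$ and $x$. The probability that $G_y>1/16$ for at least $k/2$ points of $B(y_0,2q)$ is at most $(Ne^{-q^3/16})^{k/2}\le e^{-k}$. Now condition on the $(k+1)$st largest value $b$ of $G_y+x_y$ and on the set $T$ of the $k$ points with larger values. The $G_y$ with $y\in T$ remain independent, each being conditioned to exceed $b-x_y$. The event $\mathcal E(y_0,x)$ forces $G_y\le b-x_y+4q^{-3}$ for all $y\in T$. When $b-x_y\le1/16$, this inequality has conditional probability at most
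\[
 \frac{1-e^{-4}}{1-e^{-q^3/16}}\le0.99 .
\]
Outside the event already estimated, $b-x_y\le1/16$ for at least $k/2$ points of $T$. So $\mathcal E(y_0,x)$ has probability at most
\[
 e^{-k}+0.99^{k/2}\le p_0:=e^{-k/300}.
\]

Call two events neighbours if their balls $B(y_0,2q)$ meet. Counting itself, each event has at most $D=N(N+1)^{q^9}\le e^{2q^{11}}$ neighbours. For large $q$, we have $ep_0D\le1$. This is the hypothesis of the Lov\'asz local lemma, and we run the algorithm of Moser and Tardos in rounds. In each round, give all the events new independent uniform priorities. Select each event which currently occurs and has the highest priority among its neighbours, and resample its variables.

The proof of \cite[Theorem~1.2]{MT} shows that each event is resampled a finite expected number of times. Indeed, it assigns distinct witness trees to the resamplings of a given event, shows that a given tree with $l$ vertices appears with probability at most $p_0^l$, and bounds the sum over all trees using $ep_0D\le1$. This does not need the family of events to be finite. The trees are finite here because a resampling is preceded by finitely many rounds and each event has finitely many neighbours.

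Almost surely, then, each $G_y$ is eventually constant. No event occurs in the limit, since each event has the highest priority among its neighbours in infinitely many rounds. The procedure commutes with the action of $Z$, so the law of the limit is invariant.
\end{proof}

From now on, our probability space is the set of those $G$ which have this property.

\section{Slow paths}\label{slow}

Call $\gamma$ \textbf{exceptional} if it has finite order and is conjugate to an element of length at most $4q\cdot13^N$. We assume from now on that $\gamma$ is not exceptional. This is used only in the next lemma. For $o\in\Gamma$, the set
\[
 K_o=\{g\in\langle\gamma\rangle\;|\;|o^{-1}go|\le4q\}
\]
has at most $N$ elements, and $K_{zo}=K_o$ for $z\in Z$.

\begin{lemma}\label{character}
There are unitary characters $\chi_o$ of $\langle\gamma\rangle$, depending only on $K_o$, such that $|\chi_o-1|\le1/2$ on $K_o$ and $\chi_o(\gamma)=e^{i\omega_o}$ with $1/C_q\le|\omega_o|\le\pi$.
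\end{lemma}
\begin{proof}
Cut the unit circle into $13$ arcs of length less than $1/2$. Among any $13^N+1$ characters, there are two which send each element of $K_o$ to the same arc. Their quotient is within $1/2$ of $1$ on $K_o$.

If $\gamma$ has infinite order, apply this to the characters $\gamma\mapsto\exp(ij13^{-N})$ with $0\le j\le13^N$. This gives $13^{-N}\le|\omega_o|\le1$. If $\gamma$ has finite order greater than $13^N$, apply it to all the characters. If the order is at most $13^N$, then $K_o$ does not generate $\langle\gamma\rangle$. Otherwise $\gamma$ would be a product of at most $13^N$ elements of $K_o$, and would be exceptional. So there is a non-trivial character which is trivial on $K_o$. In the last two cases, $|\omega_o|$ is at least $2\pi$ divided by the order of $\gamma$.
\end{proof}

We also need a matrix estimate. Let $\mathsf s$ be the $1$-periodic sawtooth function
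\[
 \mathsf s(u)=\sum_{j\ne0}\frac{e^{2\pi iju}}{2\pi ij},\qquad\text{so that}\quad\mathsf s(u)=\tfrac12\sign u-u\quad\text{for }|u|<1 .
\]

\begin{lemma}\label{weak}
For $1\le j\le n$, let $T_j$ and $R_j$ be measurable maps from $[0,1]$ to a real Hilbert space which vanish unless $\dist(t,s_j+\bbZ)\le2\tau$. Suppose that $|T_j|\le b/\tau$ and $|R_j|\le b'/\tau$. Then the matrix
\[
 L_{ij}=\int_0^1\!\!\int_0^1\mathsf s(t-t')\,\langle T_i(t'),R_j(t)\rangle\,dt'dt
\]
satisfies $\|L\|_w\le Cbb'n$.
\end{lemma}
\begin{proof}
A matrix $(\langle x_i,y_j\rangle)$ has trace norm at most $(\sum|x_i|^2)^{1/2}(\sum|y_j|^2)^{1/2}$. So the term $t'-t$ in $\mathsf s(t-t')$ contributes a matrix of trace norm at most $Cbb'n$.

For the term $\frac12\sign(t-t')$, cut $[0,1]$ into consecutive intervals $I_\mu$ of length $\tau$. Let $\mathcal P$ be the set of pairs $(j,\mu)$ with $\dist(I_\mu,s_j+\bbZ)\le2\tau$. Each $j$ occurs in at most $7$ pairs. If $\mu$ occurs in $n_\mu$ pairs, the square $I_\mu\times I_\mu$ contributes trace norm at most $bb'n_\mu$. The sum of these bounds is at most $7bb'n$.

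The remaining squares contribute $\frac12U^*L'U$. Here $U:\bbR^n\to\bbR^{\mathcal P}$ is given by $(Ux)_{(j,\mu)}=x_j$ and has norm at most $\sqrt7$, while
\[
 L'_{(i,\mu),(j,\mu')}=\sign(\mu'-\mu)\,\Big\langle\int_{I_\mu}T_i,\int_{I_{\mu'}}R_j\Big\rangle .
\]
Without the sign, this matrix has trace norm at most $7bb'n$. We conclude by Matsaev's weak type inequality for triangular truncation \cite[Chapter~III]{GK}, \cite{DDPS}. It states that $\|\sum_{\mu<\mu'}\Pi_\mu S\Pi_{\mu'}\|_w\le C\|S\|_1$, with an absolute constant, for any finite sequence of mutually orthogonal projections $\Pi_\mu$.
\end{proof}

\begin{proposition}\label{slowform}
For $q$ large, there is a natural form $\beta_s$ with $|\beta_s|\le C_qn$ such that
\begin{itemize}
\item[(i)] $\beta_s(\xi)\ge0$ everywhere, and $\beta_s(\xi)\ge2$ wherever $E_0\le q/100$;
\item[(ii)] at each point, $d\beta_s=\Omega_0+\Omega_1+\Omega_2$ with
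\begin{gather*}
 \rank\Omega_0\le C_q,\qquad\|\Omega_0\|\le C_qn,\\
 \rank\Omega_1\le6n/q,\qquad\|\Omega_1\|_w\le Cq^{30}n,\qquad\|\Omega_2\|_w\le Cn/q .
\end{gather*}
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Weights on the centres.} Write $\nu_t=\nu_{t,\tau}$. For $y\in\bG$, let $U_y\subset\Gamma$ be the preimage of $B(y,q)$. Let $a_y(t)=G_y+\nu_t(U_y)$ and $a_*(t)$ be the scores \eqref{score} of the image of $\nu_t$ in $\bG$. They are $1$-periodic in $t$. Choose $\theta\in\CI(\bbR)$ vanishing on $(-\infty,0]$, with $\theta'>0$ on $(0,\infty)$ and $\theta(1)=1$. There is a unique $\lambda(t)$ such that
\begin{equation}\label{level}
 \theta\big(q^3(\tfrac34-\lambda(t))\big)+\sum_{y\in\bG}w_y(t)=1,\qquad w_y(t)=\theta\big(q^3(a_y(t)-\lambda(t))\big).
\end{equation}
No term exceeds $1$, so $\lambda\ge a_*-q^{-3}$. Call $y$ \textbf{active} at time $t$ if $w_y(t)>0$. An active point has $\nu_t(U_y)>1/2$. In particular, only finitely many $y$ are ever active for a given word. By Lemma~\ref{centres}, at most $q^{12}$ are active at once. By the implicit function theorem, $\lambda$ is smooth in $(s,t)$. Moreover, $d\lambda$ is a combination of the $da_y$ of the active points, with non-negative coefficients of sum at most $1$.

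\emph{A loop in $\ell^2(\bG)$.} Fix an enumeration of $\Gamma$. Let $o\in\Gamma$ have image $y$. In each coset of $\langle\gamma\rangle$ contained in $U_y$, take the element $x$ with $|o^{-1}x|\le q$ for which $o^{-1}x$ comes first. Set $\zeta_o(gx)=\chi_o(g)$ for $g\in\langle\gamma\rangle$, and set $\zeta_o=0$ outside $U_y$. Then, for all $x\in\Gamma$ and $z\in Z$,
\[
 \zeta_o(\gamma x)=e^{i\omega_o}\zeta_o(x),\qquad\zeta_{zo}(zx)=\zeta_o(x).
\]
So $\omega_y=\omega_o$ depends only on $y$, and $\zeta_y=\zeta_o$ is well defined up to a constant phase. This phase will not affect our forms. The functions
\[
 b_y(t)=e^{-i\omega_yt}\,w_y(t)\,\nu_t(\zeta_y)
\]
are $1$-periodic and satisfy $\sum_y|b_y(t)|\le1$. They are the components of a loop $b(t)$ in $\ell^2(\bG)$. Translation of the path by $u$ multiplies the $j$th Fourier coefficient $\hat b_{y,j}$ of $b_y$ by $e^{-i(\omega_y+2\pi j)u}$.

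\emph{The form.} Let $\psi:\bbR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\beta_s=400\,q^{12}(\beta'+\beta'')$, where
\begin{align*}
 \beta'&=-\sum_y\sum_{j\ne0}\frac{\Im\big(\overline{\hat b_{y,j}}\,d\hat b_{y,j}\big)}{2\pi j}
   =\int_0^1\!\!\int_0^1\mathsf s(t-t')\Re\langle b(t'),db(t)\rangle\,dt'dt,\\
 \beta''&=-\sum_y\psi\big(q^{13}|\hat b_{y,0}|\big)\,\frac{\Im\big(\overline{\hat b_{y,0}}\,d\hat b_{y,0}\big)}{\omega_y}.
\end{align*}
These forms are smooth and invariant under translation. The construction is $Z$-equivariant and uses only functions of the path. Hence $\beta_s$ is natural.

\emph{Proof of (i).} Since $|\omega_y|\le\pi$,
\[
 \beta'(\xi)=\sum_y\sum_{j\ne0}\frac{\omega_y+2\pi j}{2\pi j}|\hat b_{y,j}|^2\ge\frac12\sum_y\sum_{j\ne0}|\hat b_{y,j}|^2 .
\]
Similarly, $\beta''(\xi)=\sum_y\psi(q^{13}|\hat b_{y,0}|)|\hat b_{y,0}|^2\ge0$. As $\sum_y|\hat b_{y,0}|\le1$, the cut-off removes at most $2q^{-13}$ from $\sum_y|\hat b_{y,0}|^2$. Thus
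\begin{equation}\label{parseval}
 (\beta'+\beta'')(\xi)\ge\frac12\int_0^1|b(t)|^2dt-q^{-13}.
\end{equation}

Suppose that $E_0\le q/100$. Then $r_0(p(t),t)\le q/50$ on a subset of $[0,1]$ of measure at least $1/2$. Fix such a $t$, and let $V\subset\Gamma$ be the ball of radius $q$ about $p(t)$. By Markov's inequality, $\nu_t(V)\ge0.98$. Hence $a_*(t)\ge0.98$, the first term in \eqref{level} vanishes, and $\sum_yw_y(t)=1$.

Let $y$ be active at time $t$, with representative $o$. Write two points of $V\cap U_y$ as $gx$ and $g'x'$, as in the definition of $\zeta_o$. Then $go$ and $g'o$ are at distance at most $4q$, that is, $g^{-1}g'\in K_o$. So the values of $\zeta_y$ on $V\cap U_y$ have modulus $1$ and are within $1/2$ of each other. Since $\nu_t(V\cap U_y)\ge0.48$, we get $|\nu_t(\zeta_y)|\ge0.24-0.02\ge1/5$. Consequently,
\[
 |b(t)|^2\ge\frac1{25}\sum_yw_y(t)^2\ge\frac{q^{-12}}{25}.
\]
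The right side of \eqref{parseval} is then at least $q^{-12}/100-q^{-13}\ge q^{-12}/200$. This proves (i).

\emph{Proof of (ii).} If $y$ is not active at time $t$, then $db_y(t)=0$. If it is, then
\begin{equation}\label{combination}
 db_y(t)=\sum_fm_{y,f}(t)\,d\nu_t(f),\qquad\sum_f|m_{y,f}(t)|\le Cq^3,
\end{equation}
where $f$ runs over the functions $1_{U_{y'}}$ and $\zeta_{y'}$ with $y'$ active. Write $db(t)=\sum_jT_j(t)e^j$. By \eqref{dnu}, $T_j(t)$ vanishes unless $\dist(t,s_j+\bbZ)\le\tau$. It has at most $q^{12}$ non-zero components, so $|T_j|\le Cq^9/\tau$. This gives the bound on $|\beta_s|$.

At a given point, at most $q^{13}$ terms of $d\beta''$ are non-zero. Each is a multiple of $d\Re\hat b_{y,0}\wedge d\Im\hat b_{y,0}$, and has norm at most $C_qn$ by Lemma~\ref{character}. We let $\Omega_0=400q^{12}d\beta''$.

To treat $d\beta'$, cut $[0,1]$ into $n/q^{13}$ intervals $I$ of length $q^{-31}\tau$, with left endpoints $t_I$. On $I$, the scores vary by at most $Cq^{-31}$. A point which is active at some time in $I$ therefore satisfies $a_y(t_I)\ge a_*(t_I)-2q^{-3}$. By Lemma~\ref{centres}, there are at most $q^{12}$ such points. Let $\mathcal W$ be the span of the real and imaginary parts of the covectors $d\nu_{t_I}(1_{U_y})$ and $d\nu_{t_I}(\zeta_y)$, over all $I$ and all such $y$. Then $\dim\mathcal W\le3n/q$.

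For $t\in I$, replace $d\nu_t(f)$ by $d\nu_{t_I}(f)$ in \eqref{combination}, keeping the coefficients. This gives a decomposition $T_j=T_j'+R_j$ in which each component of $\sum_jT'_j(t)e^j$ lies in $\mathcal W\otimes\bbC$. By \eqref{dnu}, both $T_j'$ and $R_j$ vanish unless $\dist(t,s_j+\bbZ)\le2\tau$, and
\[
 |T'_j|\le Cq^9/\tau,\qquad|R_j|\le Cq^{9-31}/\tau .
\]
The matrix of $d\beta'$ is $L-L^t$, where $L$ is the matrix of Lemma~\ref{weak} for the pair $(T,T)$ and the inner product $\Re\langle\cdot,\cdot\rangle$. Write $L=L_1+L_2$, with $L_1$ and $L_2$ the matrices of the pairs $(T,T')$ and $(T,R)$. The rows of $L_1$ lie in $\mathcal W$, so $\rank L_1\le3n/q$. By Lemma~\ref{weak}, $\|L_1\|_w\le Cq^{18}n$ and $\|L_2\|_w\le Cq^{-13}n$. It remains to set $\Omega_i=400q^{12}(L_i-L_i^t)$ for $i=1,2$.
\end{proof}

\section{The vanishing theorem}\label{proof}

We now put the two forms together.

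\begin{proof}[Proof of Theorem~\ref{vanishing}]
Suppose that $\gamma$ is not exceptional, and set
\[
 \beta=\frac{200}{q}\,\beta_f+\beta_s,\qquad I=\beta(\xi).
\]
If $\ell(v)\le qn$, then $I\ge2-1200/q\ge1$ on all of $\Sigma_n$. This follows from Propositions~\ref{fastform} and \ref{slowform}(i), by considering separately the cases $E_0\ge q/100$ and $E_0\le q/100$. With $\psi$ as above, let $\phi(x)=\psi(2x)/x$. Then
\[
 \alpha=\phi(I)\,\beta+\big(1-\psi(2I)\big)\,\alpha^0
\]
is a connection, with curvature
\begin{equation}\label{curvature}
 d\alpha=\phi(I)\,d\beta+\big(1-\psi(2I)\big)\,d\alpha^0+dI\wedge\big(\phi'(I)\beta-2\psi'(2I)\alpha^0\big).
\end{equation}
The middle term vanishes when $\ell(v)\le qn$. By translation invariance, $dI=-\iota_\xi d\beta$. Since $|\xi|\le n+\ell(v)$, the last term has norm at most $C_q(n+\ell(v))^3$, and its rank is at most $2$. In particular, Proposition~\ref{pfaffian} applies to $\alpha$.

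Collecting terms in \eqref{curvature}, we obtain for large $q$ a pointwise decomposition $d\alpha=\Omega'_0+\Omega'_1+\Omega'_2$ with the following properties.
\begin{itemize}
\item $\Omega'_0$ has rank at most an integer $k_0=C_q$, and $\|\Omega_0'\|\le C_q(n+\ell(v))^3$.
\item $\Omega'_1$ has rank at most $k_1=6n/q$, and $\|\Omega'_1\|_w\le Cq^{30}n$.
\item $\|\Omega'_2\|_w\le\epsilon n$, where $\epsilon=q^{-1/2}$ if $\ell(v)\le qn$, and $\epsilon=C$ otherwise.
\end{itemize}
Here $\Omega_2'$ contains the contributions of $d\beta_f$, of $\Omega_2$ and of $d\alpha^0$.

We estimate the singular values of $d\alpha$ in three groups. The product of the first $k_0$ is at most $C_q(n+\ell(v))^{C_q}$. Next, $\sigma_{k_0+l}(d\alpha)\le Cq^{30}n/l$. So the product of the following $k_1$ is at most
\[
 \frac{(Cq^{30}n)^{k_1}}{k_1!}\le(Cq^{31})^{6n/q}\le2^n
\]
for large $q$. There remain $k_2=n-1-k_0-k_1$ of them, and $k_2\ge n/2$ for large $n$. Since $\sigma_{k_0+k_1+l}(d\alpha)\le\epsilon n/l$, their product is at most $(\epsilon n)^{k_2}/k_2!\le\epsilon^{k_2}e^n$.

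We also have $\prod_j(1+|g_j|)\le C^ne^{a\ell(v)/4}$ and $(n+\ell(v))^{C_q}\le C_qn^{C_q}e^{a\ell(v)/4}$. The factor multiplying $|c(v)|$ in Proposition~\ref{pfaffian} is thus at most
\[
 C_qn^{C_q}C^ne^{a\ell(v)}\times
 \begin{cases}q^{-n/8}&\text{if }\ell(v)\le qn,\\ e^{-aqn/2}&\text{if }\ell(v)>qn.\end{cases}
\]
By Definition~\ref{cyclic}(i),
\[
 |c[\gamma]|\le C_qn^{C_q}\big(CB\max\{q^{-1/8},e^{-aq/2}\}\big)^n .
\]
The constant $C$ depends neither on $q$ nor on $\gamma$. Fix $q$, independently of $\gamma$, so large that the expression in parentheses is less than $1$. Letting $n\to\infty$ gives $c[\gamma]=0$. The theorem follows with $R=4q\cdot13^N$.
\end{proof}

With Proposition~\ref{weight}, this also completes the proof of Theorem~\ref{main}.

\section{The index formula for foliated boundaries}\label{foliated}

We return to the situation of the introduction, with no finiteness condition on $\Gamma$.

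\begin{assumption}\label{boundary}
The manifold $X$ is compact, even dimensional and spin. Its boundary has a connected Galois cover $\pa\tX$ with group $\Gamma$, carrying an equivariant fibration $\Phi:\pa\tX\to Y$ over a closed manifold. Near $\pa X$, the metric is \eqref{metric}, with $h$ and $\kappa$ invariant and independent of $x$, and with $\kappa$ extended by means of an invariant connection. The fibres have positive scalar curvature.
\end{assumption}

The scalar curvature of $g_\delta=\delta^{-2}\Phi^*h+\kappa$ is that of the fibres plus $O(\delta^2)$. For small $\delta$, this is therefore a metric of positive scalar curvature on $\pa X$. Let $\eta(\delta)$, $\eta_{(2)}(\delta)$ and $\eta_{[\gamma]}(\delta)$ be the invariants of its Dirac operator.

\begin{theorem}\label{index}
Under Assumption~\ref{boundary}, the Dirac operator of $g_{\cF}$ is Fredholm and
\[
 \Ind(\eth^+_X)=\int_X\widehat A(X,g_{\cF})-\frac12\lim_{\delta\to0^+}\eta_{(2)}(\delta)+\frac\rho2 .
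\]
Here $\rho=-\sum\eta_{[\gamma]}(\delta)$ for any small $\delta$, and the sum runs over finitely many non-trivial classes of elements of finite order. In particular, $\rho=0$ if $\Gamma$ is torsion-free.
\end{theorem}
\begin{proof}
Put $u=1/x$. Choose a smooth non-decreasing function $f$ with $f(u)=u$ for $u\le1$ and $f(u)=3/2$ for $u\ge2$. For large $T$, let $g^T$ be the metric obtained from $g_{\cF}=du^2+u^2\Phi^*h+\kappa$ by replacing $u^2$ with $T^2f(u/T)^2$. It has a cylindrical end with cross-section $g_\delta$, where $\delta=2/3T$. There are $u_0$ and $c>0$, independent of $T$, such that all these metrics and $g_{\cF}$ have scalar curvature at least $4c$ for $u\ge u_0$. The squares of their Dirac operators thus have discrete spectrum below $c$.

Use a quadratic partition of unity with gradients $O(1/T)$, subordinate to $\{u<T\}$ and $\{u>T/2\}$. By the min-max principle, the eigenvalues below $c/2$ on each half-spinor bundle are within $O(T^{-2})$ of the Dirichlet eigenvalues of $\{u\le T\}$. This holds both for $g^T$ and for $g_{\cF}$, and the two metrics agree on that set. Count eigenvalues below a fixed number in $(0,c/2)$ which is not in the spectrum of $\eth_X^2$. We find that the two indices agree for large $T$. By \cite{APS},
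\begin{equation}\label{aps}
 \Ind(\eth_X^+)=\int_{u\le T}\widehat A(X,g_{\cF})+\int_{T\le u\le2T}\widehat A(X,g^T)-\frac{\eta(\delta)}2 .
\end{equation}

The first integral converges to $\int_X\widehat A(X,g_{\cF})$ by the local computation in \cite{LMP}; see also \cite[\S~8]{Rochon}. In the second, substitute $u=Tu'$. The metric becomes $T^2(du'^2+f(u')^2\Phi^*h)+\kappa$, which is locally an adiabatic family over $[1,2]\times Y$. By \cite[\S~4]{BC}, its $\widehat A$-form converges to the product of the $\widehat A$-forms of the vertical bundle and of the base. The first is pulled back from $\pa X$. The second is pulled back from $Y$, because the metric of the base is conformal to a product. The limit has no $du'$ component, so the second integral tends to $0$.

Finally, the Dirac operator of $g_\delta$ and its lift are invertible for small $\delta$. The derivatives of $\eta(\delta)$ and $\eta_{(2)}(\delta)$ are then given by the same local integral \cite{CG,PS1}, so $\rho=\eta_{(2)}(\delta)-\eta(\delta)$ is constant. Letting $T\to\infty$ in \eqref{aps} gives the existence of the limit and the formula. The description of $\rho$ follows from \eqref{sum} and Theorem~\ref{main}.
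\end{proof}

For finite $\Gamma$, the limit is computed in \cite{BC} and we recover \eqref{rochon}. The following example shows what the vanishing of $\rho$ gives for infinite $\Gamma$.

\begin{example}
Let $W$ be a closed odd dimensional spin manifold of positive scalar curvature whose fundamental group $\Gamma$ is torsion-free. Let $\Gamma$ act by isometries on a closed connected even dimensional spin manifold $Y$, and suppose that $\pa X=(\widetilde W\times Y)/\Gamma$, with its locally product metric. On the cover $\widetilde W\times Y$ the heat kernel is a product, so $\eta_{(2)}(\delta)=\widehat A(Y)\,\eta_{(2)}(\widetilde W)$. Applying Corollary~\ref{rho} to $W$ as well, we get
\[
 \Ind(\eth_X^+)=\int_X\widehat A(X,g_{\cF})-\frac12\widehat A(Y)\,\eta(W).
\]
The boundary term does not depend on the holonomy of the foliation.
\end{example}

\section{Some applications}\label{applications}

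Along a residual tower of finite covers, one expects normalized eta invariants to converge to the $L^2$-eta invariant, as in \cite{CG}; compare \cite{WXY}. Under our hypothesis, they reach it after finitely many steps.

\begin{corollary}
Under Assumption~\ref{positive}, let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of finite index in $\Gamma$ with trivial intersection. Then
\[
 \frac{\eta(\tM/\Gamma_k)}{[\Gamma:\Gamma_k]}=\eta_{(2)}
\]
for all large $k$. In particular, $\rho_{(2)}$ is rational if $\Gamma$ is residually finite.
\end{corollary}
\begin{proof}
Apply \eqref{sum} to $\pi=\ell^2(\Gamma/\Gamma_k)$, whose character vanishes outside $\Gamma_k$. For large $k$, this subgroup misses the finitely many classes with $\eta_{[\gamma]}\ne0$. This gives the equality. It also shows that $\rho_{(2)}=\rho_\pi/\dim\pi$, and $\rho_\pi$ is rational when $\pi$ has finite image \cite{APS}.
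\end{proof}

The next consequence extends Atiyah's $L^2$-index theorem to manifolds with boundary.

\begin{corollary}
Let $X$ be a compact even dimensional spin manifold whose metric is a product near $\pa X$ and has positive scalar curvature on $\pa X$. For any Galois cover of $X$ with torsion-free group, the $L^2$-index of the Atiyah--Patodi--Singer problem on the cover equals the index on $X$. In particular, it is an integer.
\end{corollary}
\begin{proof}
The boundary operators are invertible. By \cite{APS} and \cite{Ramachandran}, the two indices are $\int_X\widehat A-\frac12\eta_{(2)}$ and $\int_X\widehat A-\frac12\eta$. Apply Corollary~\ref{rho} to each component of $\pa X$ and to a component of its preimage.
\end{proof}

We end with the foliated bundles of Benameur and Piazza \cite{BP}. Let $M$ be closed, odd dimensional and spin. Let $\Gamma$ act by homeomorphisms on a compact metric space $T$, preserving a probability measure $\mathbf m$. Consider an equivariant family of metrics on $\tM$, depending continuously on $y\in T$ in the smooth topology. It defines metrics on the leaves $\tM/\Gamma_y$ of $(\tM\times T)/\Gamma$, where $\Gamma_y$ is the stabilizer of $y$. The foliated rho invariant is the measured eta invariant of the covers $\tM$ minus that of the leaves. Summing the heat kernel over $\Gamma_y$, we can write it as
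\[
 \rho^{\mathbf m}=-\sum_{g\ne e}\int_{T^g}\eta_g(y)\,d\mathbf m(y).
\]
Here $T^g$ is the fixed set of $g$, and $\eta_g(y)$ is given by \eqref{etag} for the metric indexed by $y$.

\begin{theorem}
If $\Gamma$ is torsion-free and the leaves have positive scalar curvature, then $\rho^{\mathbf m}=0$.
\end{theorem}
\begin{proof}
Identify the spaces of $L^2$-spinors of all the metrics with that of one invariant metric, in the canonical way. The positive spectral projections $P_y$ then have matrix entries with $P_{gy}(gu,gv)=P_y(u,v)$. The proofs of Lemmas~\ref{heat} and \ref{split} use only bounds which are uniform in $y$. They give the same estimates, with the norms replaced by the suprema over $y$ and $u$ of the weighted sums over the row $u$.

Put $v_j=g_1\cdots g_j$ and, in place of \eqref{cdef}, define
\[
 c(g_1,\ldots,g_n)=\int_{T^{v_n}}\sum_i\Tr\big(1_iP_y(e,v_1)P_y(v_1,v_2)\cdots P_y(v_{n-1},v_n)1_i\big)\,d\mathbf m(y).
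\]
Properties (i) and (iii) of Definition~\ref{cyclic} follow as in Proposition~\ref{weight}. For (ii), move the first factor to the end and notice that $P_y(e,v_1)=P_y(v_n,v_nv_1)$ when $y\in T^{v_n}$. Then translate by $g_1^{-1}$ and use the invariance of $\mathbf m$. Thus $c$ is a cyclic weight, and Theorem~\ref{vanishing} gives $\rho^{\mathbf m}=-2\sum_{[\gamma]\ne[e]}c[\gamma]=0$.
\end{proof}

\end{document}
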